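\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\newcommand{\oY}{\overline Y}
\newcommand{\pD}{{}^pD}
\newcommand{\disc}{\operatorname{disc}}

\begin{document}

\title[Three squares of primes]{Squarefree polynomials over a large finite field are sums of three squares of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
Hua \cite{hua} proved that every large integer congruent to $5$ modulo $24$ is a sum of five squares of primes. He also proved that almost every integer congruent to $3$ modulo $24$ and prime to $5$ is a sum of three. Conjecturally the second statement has only finitely many exceptions. This is open; see \cite{hk} for the exceptional set, and the recent preprint \cite{four} for four squares.

We consider the same problem in $\F_q[T]$, where $q$ is odd and fixed. A polynomial $N$ of large degree is to be written as a sum of squares of irreducible polynomials of degree $\lceil\frac12\deg N\rceil$. Such sums were studied by Car \cite{car}. For an individual $N$ the circle method needs five squares, and its recent geometric versions \cite{s2,hl} likewise need more than $2k$ summands for $k$-th powers. For large $q$ the binary linear problems were solved in \cite{ss,gwx}. We know of no earlier result on three squares of primes for an individual $N$.

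We prove that for every large odd $q$, prime or not, \emph{every squarefree $N$ of large degree is a sum of three such squares}. The number of representations obeys the Hardy--Littlewood formula with a power saving. The same holds if the repeated factors of $N$ make up a small part of its degree, and it follows that four squares suffice for all $N$ of large degree. We do not settle the three squares problem for $N$ with a large square factor. Some restriction on that factor is necessary for the asymptotic formula, see \ref{example}.

\subsection{}
The circle method gives the formula in mean square over $N$. We show that this estimate survives when we fix the coefficients of $N$ one at a time, until the remaining interval is too short to contain an exception. Each step requires a bound for vanishing cycles, which we compute on a compactification built from Jacobians of hyperelliptic curves.

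Several ingredients have a history. Sawin \cite{s1} obtained estimates for fixed $q$ by confining vanishing cycles to a small locus and bounding Betti numbers. Vanishing cycles of a direct image are controlled by a dimension count on a proper model in \cite[2.5--2.7]{fkm}. The relation between binary forms and hyperelliptic Jacobians is classical \cite{mu}, and was applied to equidistribution in \cite{st}. Lemma \ref{lift} adapts the form of Newton's method used by Drinfeld \cite{dr}.

\section{Reduction to the Key Proposition}

\subsection{Notation}

\subsubsection{}
Let $q$ be odd, $k=\overline\F_q$, and $Q=q^\nu$ with $\nu\ge1$. Let $V_j=H^0(\PP^1,\CO(j))$ be the space of polynomials of degree at most $j$. For $x\in V_j$ we write $x(\infty)$ for the coefficient of $T^j$. A \emph{prime} is a monic irreducible $P\in\F_Q[T]$. We put $|P|=Q^{\deg P}$, and $\chi_P$ is the quadratic character modulo $P$. The von Mangoldt function $\Lambda$ equals $\deg P$ on the powers of a prime $P$, and $0$ elsewhere.

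Fix $a_1,a_2,a_3\in\F_q^\times$ with $a_i+a_j\ne0$ for $i\ne j$. For $N\in V_{2n}(\F_Q)$ with $N(\infty)=a_1+a_2+a_3$ put
$$R_Q(N)=\sum_{a_1x_1^2+a_2x_2^2+a_3x_3^2=N}\Lambda(x_1)\Lambda(x_2)\Lambda(x_3),$$
where the $x_i\in\F_Q[T]$ are monic of degree $n$. The singular series is the product, ordered by degree,
$$\fS_Q(N)=\prod_P\delta_P,\qquad
\delta_P=\frac{|P|}{(|P|-1)^3}\,\#\Big\{x\in\big((\F_Q[T]/P)^\times\big)^3:\ \sum a_ix_i^2=N\Big\}.$$
The \emph{powerful part} of $N$ is the product of the prime powers $P^j\,\|\,N$ with $j\ge2$.

The letter $C$ stands for various absolute constants, and $n,q$ are assumed to exceed suitable absolute constants. The symbols $\ll$ and $O$ refer to $\nu\to\infty$. Their constants may depend on $n$, $q$ and the fixed data.

\subsubsection{}
\label{sheaves}
We use $\overline{\mathbb Q}_\ell$-sheaves, $\ell\nmid q$, and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Inverse images and $R\pi_!$ preserve upper bounds for weights \cite{de}. A simple mixed perverse sheaf is pure. A mixed complex $K$ has weights $\le w$ iff each ${}^pH^iK$ has weights $\le w+i$ \cite[5.3.4, 5.4.1]{bbd}.

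For a function $f$ on a scheme of finite type over $k$ we have the triangle $K|_{f=0}\to\Psi_fK\to\Phi_fK$ of nearby and vanishing cycles. It commutes with proper direct images. The functors $\Psi_f[-1]$ and $\Phi_f[-1]$ are exact for the perverse $t$-structure \cite[4.5, 4.6]{il}. If $f$ is the projection $X\times\mathbb A^1\to\mathbb A^1$ and $K$ comes from $X$, then $\Phi_fK=0$ \cite[2.16]{sga}.

\subsection{}
\label{main}
{\bf Theorem.} {\em There are absolute constants $q_0,n_0,C$ with the following property. Let $q\ge q_0$ be odd and $n\ge n_0$. Let $N\in V_{2n}(\F_q)$ have degree $2n$ or $2n-1$, with $N(\infty)=a_1+a_2+a_3$. Suppose that the powerful part of $N$ has degree at most $n/3000$. Then}
$$\big|R_q(N)-\fS_q(N)\,q^n\big|\le q^{\,n-n/10000},\qquad \fS_q(N)\ge(\log n)^{-C}.$$

\subsubsection{Corollary}
{\em Let $q$ be odd and large, let $N\in\F_q[T]$ have large degree, and put $n=\lceil\frac12\deg N\rceil$.

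a) If the powerful part of $N$ has degree at most $n/3000$, then $N$ is a sum of three squares of irreducible polynomials of degree $n$.

b) In all cases $N$ is a sum of four such squares.}

\begin{proof}
a) The quadric $\sum\lambda_i^2=N(\infty)$ has at least $q^2-q$ points. So we can choose one for which the $a_i=\lambda_i^2$ satisfy our conditions. For given $x_1$, the polynomial $\sqrt{a_2}\,x_2+\sqrt{-a_3}\,x_3$ has a known leading coefficient and divides $N-a_1x_1^2\ne0$. This leaves at most $4^n$ pairs $(x_2,x_3)$. Hence proper prime powers contribute at most $C^nq^{n/2}$ to $R_q(N)$.

b) Choose a square $a\ne0,N(\infty)$ in $\F_q$. It suffices to find a prime $x$ of degree $n$ such that a) applies to $N-ax^2$. If a) does not apply, then $N-ax^2=DG^2$ with $G$ monic of degree $j>n/9000$.

The congruence $ax^2\equiv N\bmod G^2$ has at most $2^jq^{\deg G_1}$ solutions, where $G_1$ is the largest monic divisor of $G$ with $G_1^2\mid N$. The sum of this bound over $G$ is at most $4^nq^j$. So each $j\le3n/4$ excludes at most $4^n\max(q^{n-j},q^j)$ monic $x$.

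If $j>3n/4$, then $\deg D<n/2$. Fix $D$. The function $\sqrt a\,x+\sqrt{-D}\,G$ on the normalized double cover of $\PP^1_k$ (which may be reducible) has norm $N$. Its divisor can be chosen in at most $C^n$ ways, and each choice leaves at most two monic $x$. Altogether at most $C^nq^{n-n/9000}$ polynomials are excluded, which is less than the number of primes of degree $n$.
\end{proof}

\subsubsection{Remark}
\label{example}
Take $q\equiv11\bmod12$, so that $3=\lambda^2$ in $\F_q$ and $-1$ is not a square. Let $a_i=1$ and $N=3G^2$, where $G$ is monic and reducible of odd degree $n$. All the $\delta_P$ are positive. A solution in primes gives $x_1^2+x_2^2=(\lambda G-x_3)(\lambda G+x_3)$. The first factor has odd degree, so it has a prime divisor of odd degree, and this prime must divide $x_1$ and $x_2$. Thus $x_1=x_2$, and by symmetry $x_1=x_2=x_3=G$, a contradiction.

\subsection{The singular series}
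\label{series}
From now on $N$ is as in the Theorem. Write $N=sN_1$, where $s$ is the powerful part, and put $e=\deg s$, $h_0=\deg N_1\ge2n-1-e$. For $h\le h_0$ let
$$Z_h=\{M=sM_1:\ \deg(M_1-N_1)<h,\ M_1\text{ is squarefree and prime to }s\}.$$
This is an open subset of an $h$-dimensional affine space, and it contains $N$. Put $Z=Z_{h_0}$. No element of $Z(k)$ is a square in $k(T)$.

{\bf Lemma.} {\em There is a virtual mixed lisse sheaf $\mathcal S$ on $Z$, of total rank at most $C^n$, whose trace at any $M\in Z(\F_Q)$ differs from $Q^n\fS_Q(M)$ by at most $C^nQ^{n/2}$. Moreover $\fS_Q(M)\ge(\log n)^{-C}$.}

\begin{proof}
Let $\Gamma\cong(\mathbb Z/2)^5$ be generated by the symbols $[-1],[a_1],[a_2],[a_3],[M]$. Consider the following elements of $\mathbb Z[\Gamma][[t]]$, where $\beta=\sum_{i<j}[-a_ia_j]$:
$$F=\frac{1+([-a_1a_2a_3M]-3)t+(3+\beta+\sum_i[a_iM])t^2}{(1-t)^3},\qquad
F_0=\frac{1-(2+\beta)t}{(1-t)^2}.$$
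Count points on diagonal quadrics and use inclusion--exclusion. We find that $\delta_P$ is obtained from $F$ if $P\nmid M$, and from $F_0$ if $P\mid M$, by substituting $t=|P|^{-1}$ and $[g]=\chi_P(g)$. Therefore
\begin{equation}\label{delta}
|\delta_P-1|\le\frac C{|P|}\ \text{ for all }P,\qquad
\Big|\delta_P-1-\frac{\chi_P(-a_1a_2a_3M)}{|P|}\Big|\le\frac C{|P|^2}\ \text{ for }P\nmid M.
\end{equation}
By Weil's theorem
\begin{equation}\label{weil}
\Big|\sum_{\deg P=d}\chi_P(-a_1a_2a_3M)\Big|\le CnQ^{d/2}.
\end{equation}
Use the first bound in \eqref{delta} for $\deg P\le4\log n$ and for $P\mid M$, and the other two bounds for the remaining primes. This gives $|\log\fS_Q(M)|\le C\log\log n$.

Write $F=\prod_{i\ge1}\prod_{g\in\Gamma}(1-gt^i)^{-m_{i,g}}$ with $m_{i,g}\in\mathbb Z$, and similarly for $F_0$. Taking logarithms we get $|m_{i,g}|\le C^i$ by induction. Substitute $t=u^{\deg P}$ and multiply over $P$. The result is a series $\sum c_j(M)u^j$, which is a product of factors $\det(1-u^i\,\mathrm{Fr},\mathcal H_M)^{\pm1}$.

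For the factors coming from $F$, the space $\mathcal H_M$ is a cohomology group with compact supports of the Kummer sheaf of $g$ on $\mathbb A^1-\{M=0\}$. The ramification is tame, along a divisor \'etale over $Z$. So $\mathcal H$ is lisse on $Z$ \cite[Appendice]{sga}, of rank $\le2n+1$ and weights $\le2$. For $i=1$ only $g=[-a_1a_2a_3M]$ occurs, and then the weights are $\le1$. For the factors coming from $F_0$, the sheaf $\mathcal H$ is the permutation sheaf of the distinct roots of $M$, twisted by a constant character. It is lisse of weight $0$.

Expand the determinants in symmetric and exterior powers. Then $c_j$ is the trace of a virtual lisse sheaf of weights $\le j$. Its total rank is at most the coefficient of $u^j$ in $\prod_i(1-u^i)^{-nC^i}$, hence at most $C^{n+j}$. Thus $|c_j|\le C^{n+j}Q^{j/2}$. By \eqref{delta} and \eqref{weil} the Euler product converges uniformly for $|u|\le Q^{-2/3}$, so $\fS_Q(M)=\sum c_j(M)Q^{-j}$. We take for $\mathcal S$ the sum of Tate twists whose trace is $\sum_{j\le n}c_jQ^{n-j}$.
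\end{proof}

\subsection{Extension of the ground field}
\label{large}
It is enough to prove the Theorem in the limit $\nu\to\infty$, with a saving proportional to $n$.

{\bf Proposition.} {\em $R_Q(N)-Q^n\fS_Q(N)\ll Q^{\,n-n/6000}$.}

Let us deduce Theorem \ref{main}. We claim that $R_{q^\nu}(N)$ is a sum of at most $C^n$ terms $\pm\alpha^\nu$, with $\alpha\in\mathbb C$ independent of $\nu$.

We have $\Lambda(x)=-\sum_{dy=x}\mu(d)\deg d$. A monic $d$ of degree $j$ is squarefree iff $bd'\equiv1\bmod d$ for some $b\in V_{j-1}$, and then $b$ is unique. Let $\psi$ be a nontrivial additive character of $\F_q$, extended to $\F_Q$ by the trace, and let $G=\sum_{v\in\F_q}\psi(v^2)$. For squarefree $d$ the Hasse--Davenport relation gives
$$\mu(d)=(-G)^{-j\nu}\sum_{v\in\F_Q[T]/d}\psi(\operatorname{Tr}v^2).$$
Here $\operatorname{Tr}v^2$ is the coefficient of $T^{j-1}$ in the remainder of $v^2d'$ modulo $d$.

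Insert these formulas for $x_1,x_2,x_3$. Take as variables the coefficients of $d_i,y_i,b_i,v_i$ and of the quotients and remainders, and detect all the equations by additive characters. For fixed degrees $j_1,j_2,j_3$ we obtain $-j_1j_2j_3\,\alpha^\nu$ times the complete exponential sum of a polynomial of degree $\le5$ in at most $Cn$ variables. By Bombieri \cite{bo}, the $L$-function of such a sum has at most $C^n$ zeros and poles. The claim follows.

By Lemma \ref{series}, the difference between $R_{q^\nu}(N)$ and the trace of $\mathcal S$ at $N$ is also a sum of at most $C^n$ terms $\pm\alpha^\nu$. By the Proposition, the terms with $|\alpha|>q^{n-n/6000}$ cancel. Taking $\nu=1$ we get $|R_q(N)-q^n\fS_q(N)|\le C^nq^{n-n/6000}$. For large $q$ this is the Theorem.

\subsection{The mean square}
\label{mean}
{\bf Lemma.} $\displaystyle\sum_{M\in Z(\F_Q)}\big|R_Q(M)-Q^n\fS_Q(M)\big|^2\ll Q^{\,4n-n/100}$.

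\subsubsection{}
For a linear form $\alpha$ on $V_{2n}(\F_Q)$ put $S(\alpha)=\sum\Lambda(x)\psi(\alpha(x^2))$, with $x$ monic of degree $n$. Then
$$R_Q(M)=Q^{-2n-1}\sum_\alpha S(a_1\alpha)S(a_2\alpha)S(a_3\alpha)\,\psi(-\alpha(M)).$$
Let $\rho=\rho(\alpha)$ be the least degree of an effective divisor $D$ on $\PP^1$ such that $\alpha$ factors through the restriction to $D$. For $\alpha\neq0$ the apolar ideal of $\alpha$ is a complete intersection of degrees $\rho\le2n+2-\rho$ (Sylvester, Macaulay). Hence $D$ is unique if $\rho\le n$, and for $l\le n$ the pairing $\alpha(xy)$ on $V_l\times V_{2n-l}$ has rank $\min(l+1,\rho)$. Put $L=\lfloor n/8\rfloor$ and $U=\lfloor L/5\rfloor$.

\subsubsection{Major arcs}
There are $O(Q^{2L})$ forms with $\rho\le L$. For them we use the prime number theorem with prescribed residue and leading coefficients, whose error is $O(Q^{n/2})$ by Weil's theorem (see \cite{ha} for the characters involved). It gives
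$$S(a_i\alpha)=Q^n\,\mathbb E\,\psi(a_i\alpha(x^2))+O(Q^{n/2+L}).$$
The mean is over the invertible sections $x$ of $\CO_D(n)$, subject to $x(\infty)=1$ if $\infty\in D$.

So these forms contribute $Q^{n-1}\sum_{\deg D\le L}\gamma_D+O(Q^{n/2+3L})$. Here $\gamma_D$ is the sum of $\mathbb E\,\psi(\alpha(\sum a_ix_i^2-M))$ over the forms with minimal divisor $D$, and it is multiplicative in $D$. By Hensel's lemma it vanishes unless $D$ is reduced. Also $\gamma_P=\delta_P-1$ and $\gamma_\infty=Q-1$.

By \eqref{delta} and \eqref{weil}, the product $\prod_P(1+\gamma_Pv^{\deg P})$ is holomorphic and $O(1)$ for $|v|\le Q^{1/3}$. So its $j$-th coefficient is $O(Q^{-j/3})$. The major arcs therefore contribute $Q^n\fS_Q(M)+O(Q^{n-L/3})$, uniformly in $M$.

\subsubsection{Minor arcs}
Let $\rho>L$. By Vaughan's identity, $S(\alpha)$ is a combination of $O(1)$ sums $\sum a(d)b(y)\psi(\alpha(d^2y^2))$ with coefficients $O(1)$. Here $d,y$ are monic of degrees $j,l$ with $j+l=n$. Either $j\le2U$ and $b=1$, or $j,l>U$.

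In the first case, the quadratic form $\alpha(x^2)$ has rank at least $\rho-2j-2\ge U-1$ on $dV_{l-1}$. So the sum is $O(Q^{n-(U-1)/2})$.

In the second case, two applications of Cauchy's inequality bound the sum by $O(Q^{n+2}\eta^{1/4})$, where
$$\eta=\mathbb E\,\psi(\alpha(d_1d_2y_1y_2)),\qquad d_1,d_2\in V_j,\quad y_1,y_2\in V_l.$$
This is the probability that $d_1d_2y_1$ lies in a certain subspace of $V_{2n-l}$ of codimension $>U$. A nonzero polynomial has $O(Q^2)$ such factorizations, and the product vanishes with probability $O(Q^{-U})$. Hence $\eta\ll Q^{-U}$.

Thus $S(\alpha)\ll Q^{n+2-U/4}$. The equation $uv=u'v'$ has $O(Q^{2n+3})$ solutions in $V_n$, so $Q^{-2n-1}\sum_\alpha|S(\alpha)|^4\ll Q^{2n+3}$. By Parseval's identity and H\"older's inequality, the sum over $M$ of the squared minor arc contributions is $O(Q^{4n+7-U/2})$. Lemma \ref{mean} follows. $\Box$

\subsection{Small classes}
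\label{small}
Put
$$m=\lfloor n/1400\rfloor,\qquad \omega=2n+e+6-7m.$$
The Grothendieck group of mixed complexes on $Z_h$ is freely generated by the simple perverse sheaves. Call a class $\xi$ \emph{small} if it involves only those of weight $\le h+\omega$. Let $t_\xi$ be its trace function. The following is a form of the orthogonality relations, cf.\ \cite[1.7]{ka}.

\subsubsection{Lemma}
\label{orth}
{\em The class $\xi$ is small iff $\sum_{M\in Z_h(\F_Q)}|t_\xi(M)|^2\ll Q^{h+\omega}$.}

\begin{proof}
For a perverse sheaf of weight $w$, the sheaf $\mathcal H^{-i}$ has weights $\le w-i$ and support of dimension $\le i$. This proves the bound for small classes.

Conversely, assume the bound and discard the constituents of weight $\le h+\omega$. If any remain, choose a maximal one among their supports, of dimension $d$ say. On a smooth dense open subset $S$ of it, the class is a nonzero combination $\sum n_i[\mathcal L_i]$ of distinct irreducible lisse sheaves. Their largest weight $w$ exceeds $h+\omega-d$. By the trace formula, Deligne's bound and Schur's lemma, the Ces\`aro mean over $\nu$ of $Q^{-d-w}\sum_{S(\F_Q)}|t_\xi|^2$ is the sum of $n_i^2$ over the sheaves of weight $w$. This is positive, a contradiction.
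\end{proof}

\subsubsection{}
Let $Y$ be the scheme of triples of monic polynomials of degree $n$ with $\sum a_ix_i^2\in Z$, and let $\pi:Y\to Z$ be the projection. Let $\mathcal P_i$ be the direct image on $Y$ of the constant sheaf on the zero scheme of $x_i$. Since $\det(1-u\,\mathrm{Fr},\mathcal P_{i,x})=\prod_{P\mid x_i}(1-u^{\deg P})$, we have
$$\Lambda(x_i)=\sum_j(-1)^{j-1}j\operatorname{tr}(\mathrm{Fr},\wedge^j\mathcal P_{i,x}).$$
So $R_Q$ is the trace function of an integral combination of the complexes
\begin{equation}\label{K}
K=R\pi_!\mathcal F,\qquad \mathcal F=\wedge^{j_1}\mathcal P_1\otimes\wedge^{j_2}\mathcal P_2\otimes\wedge^{j_3}\mathcal P_3,
\end{equation}
which have weights $\le0$. Let $\xi$ be this combination minus $\mathcal S$.

We have $h_0+\omega\ge4n-n/200$. So Lemmas \ref{series}, \ref{mean} and \ref{orth} show that $\xi$ is small on $Z_{h_0}$. If it is also small on $Z_{6m}$, then
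$$|t_\xi(N)|^2\ll Q^{6m+\omega}=Q^{2n+e+6-m}\le Q^{2n-n/3000},$$
and Proposition \ref{large} follows. Thus it remains to pass from $Z_{h+1}$ to $Z_h$ for $h\ge6m$.

\subsection{}
\label{key}
Let $f$ be the coefficient of $T^h$ in $M_1-N_1$. It is a coordinate on $Z_{h+1}$ with zero locus $Z_h$.

{\bf Key Proposition.} {\em Let $6m\le h<h_0$, and let $K$ be as in \eqref{K}. Then}
$$\Phi_f(K|_{Z_{h+1}})\in\pD^{\le h+\omega-1}.$$

Assume this, and suppose that $\xi$ is small on $Z_{h+1}$. For each $K$ let $K'$ and $K''$ be the perverse truncations of $K|_{Z_{h+1}}$ in degrees $\le h+1+\omega$ and $>h+1+\omega$. Write $\xi=\xi'+\xi''$ accordingly, with $\mathcal S$ included in $\xi''$. The complex $K'$ has weights $\le0$, so $\xi'$ is small. Hence $\xi''$ is small too.

By the Key Proposition and the exactness of $\Phi_f[-1]$, the functor $\Phi_f$ kills $K''$ and every simple constituent $\mathcal G$ of $\xi''$. So $\mathcal G|_{Z_h}[-1]$ is perverse, of weights $\le h+\omega$. Thus $\xi''|_{Z_h}$ is small.

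We also have $\Phi_fK'=\Phi_fK$. In the triangle $\Phi_fK'[-1]\to K'|_{Z_h}\to\Psi_fK'$ both outer terms lie in $\pD^{\le h+\omega}$. So does the middle one, and it has weights $\le0$. Hence $\xi'|_{Z_h}$ is small.

The Theorem is thereby reduced to the Key Proposition.

\section{Proof of the Key Proposition}

\subsection{A compactification}
We now work over $k$. Choose $b_i$ and $\iota$ with $b_i^2=a_i$, $\iota^2=-1$, and replace $x_i$ by $b_ix_i$. Then $Y$ is given in $V_n^3$ by $x_i(\infty)=b_i$ and $\sum x_i^2\in Z$. Roots of elements of $V_j$ are counted on $\PP^1$, but by the roots of $M_1$ we mean its finite roots.

\subsubsection{}
Let $E$ be a rank $2$ bundle on $\PP^1$ with trivialized determinant. A \emph{form} on $E$ is a symmetric bilinear form $B$ with values in $\CO(n)$. Forms correspond to traceless maps $\varphi:E\to E(n)$ by $B(\sigma,\tau)=\sigma\wedge\varphi\tau$, and $\varphi^2$ is a scalar $\disc B\in V_{2n}$. We have
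$$B(\sigma,\tau)^2-B(\sigma,\sigma)B(\tau,\tau)=(\sigma\wedge\tau)^2\disc B.$$
If $\sigma_1\wedge\sigma_2=1$, then $\disc B=x_1^2+x_2^2+x_3^2$, where
\begin{equation}\label{x}
x_1=B(\sigma_1,\sigma_2),\quad x_2=\tfrac12B(\sigma_1+\sigma_2,\sigma_1-\sigma_2),\quad
x_3=\tfrac\iota2B(\sigma_1+\iota\sigma_2,\sigma_1-\iota\sigma_2).
\end{equation}
If $\disc B$ is not a square, then $B(\sigma,\sigma)\ne0$ for every rational section $\sigma\ne0$.

\subsubsection{}
For $M\in Z$ the curve $\eta^2=M$ in the total space of $\CO(n)$ is integral. Pairs $(E,\varphi)$ with $\deg E=0$ and $\varphi^2=M$ correspond to torsion-free sheaves of rank one and fixed degree on this curve \cite[3.6]{bnr}. These sheaves are parametrized by the compactified Jacobian, which is projective over $Z$ and has a universal sheaf \'etale locally on $Z$ \cite{ak}. The Key Proposition is \'etale local on $Z$, so we make such a base change without changing notation.

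Let $\oY$ parametrize the following data: a pair $(E,\varphi)$ as above; a nonzero pair $(\sigma_1,\sigma_2)\in H^0(E)^2$ up to a common scalar; and six lines in $H^0(E)$ containing respectively
\begin{equation}\label{six}
\sigma_1,\quad\sigma_2,\quad\sigma_1\pm\sigma_2,\quad\sigma_1\pm\iota\sigma_2.
\end{equation}
It is closed in a product of projective bundles over the compactified Jacobian, so it is proper over $Z$. By \eqref{x}, $Y$ is a closed subscheme of the open set $\sigma_1\wedge\sigma_2\ne0$. We extend $\mathcal F$ by zero to $\oY$, and write $\oY_h$ for the preimage of $Z_h$.

\subsubsection{Charts}
\label{chart}
At a point of $\oY$ at most one of the sections \eqref{six} vanishes. The binary octahedral group permutes them transitively up to scalars, and acts on the $x_i$ by signed permutations. These preserve our hypothesis on the $b_i$. So we may assume that only $\sigma_2$ can vanish.

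Near such a point write $(\sigma_1,\sigma_2)=(\sigma,t\tau)$, where $\tau$ spans the second line. If $\sigma_2\neq0$ we take $t=1$ identically. Otherwise $t$ vanishes at the point. We call these the cases $t=1$ and $t=0$. A nearby point with values in a local ring is given by $(E,B,\sigma,\tau,t)$. Put $M=\disc B$ and
$$c=\sigma\wedge\tau,\qquad X=(u,y,w)=(B(\sigma,\sigma),B(\sigma,\tau),B(\tau,\tau)).$$
Thus $X$ is a form on $\CO^2$ with discriminant $y^2-uw=c^2M$.

The subscheme $Y$ is defined by $tc\ne0$ and by equations involving only $t$, $c$ and $X(\infty)$. One of them is $tw(\infty)=-(b_2+\iota b_3)c$. Since $a_2+a_3\ne0$, it can be written
\begin{equation}\label{kappa}
c=\kappa t,\qquad\text{where }\ \kappa=-w(\infty)/(b_2+\iota b_3).
\end{equation}
On $Y$ the three polynomials agree, up to invertible scalars, with
$$x_1=y,\qquad x_2=u-t^2w,\qquad x_3=u+t^2w.$$
From now on $x_i$ has this meaning. Where \eqref{kappa} holds we have
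\begin{equation}\label{H}
wx_2=y^2-t^2H_+,\qquad wx_3=y^2-t^2H_-,\qquad H_\pm=\kappa^2M\pm w^2.
\end{equation}
Only the closure of $Y$ matters for vanishing cycles. So we consider only closed points satisfying \eqref{kappa}. In particular $t=0$ implies $c=0$.

\subsubsection{The boundary}
\label{boundary}
At a closed point with $c=0$, the sections $\sigma,\tau$ lie in a line subbundle $\CO(\mu)\subset E$ with $\mu\ge0$, and $E\cong\CO(\mu)\oplus\CO(-\mu)$. They are given by nonzero $\alpha,\beta\in V_\mu$. The restriction of $B$ to $\CO(\mu)$ is a nonzero $g\in V_{n-2\mu}$, and
$$X=g\,(\alpha^2,\alpha\beta,\beta^2),\qquad x_1=g\alpha\beta,\qquad x_{2},x_3=g(\alpha^2\mp t^2\beta^2).$$
If $t=1$, the six polynomials $\alpha,\beta,\alpha\pm\beta,\alpha\pm\iota\beta$ are nonzero.

The other two entries $g_1,g_2$ of $B$ satisfy $g_1^2-gg_2=M$. In particular $g$ has no multiple root at a root of $M_1$. Given $M$ and $g$, the pair $(E,B)$ with its subbundle is determined by the class of $g_1$ modulo $g$, which is a square root of $M$. These square roots form a variety of dimension at most $\sum_z\lfloor\frac12\operatorname{ord}_zM\rfloor\le e$. So, for fixed $M$, $\mu$ and $t\in\{0,1\}$, the boundary is covered by the $n+3$ parameters $(g,\alpha,\beta)$ and at most $e$ others.

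\subsection{Good points}
\label{good}
Put $r=14m$, so that $r\le n/100$. A form on $E$ is \emph{free} if no nonzero symmetric form on $E$ with values in $\CO(9r)$ is orthogonal to it for the polarized discriminant. The \emph{multiple part} of a nonzero $x\in V_n$ is the part of its divisor supported at the multiple roots.

Fix a closed point of $\oY$, and let $z\in\PP^1(k)$.
\begin{itemize}
\item $z$ is \emph{ordinary} if $t=0$, $\alpha(z)=0$, $z$ is a simple root of $x_1$, and $H_+H_-(z)\ne0$.
\item $z$ is \emph{special} if it is a multiple root of some $x_i$ and is not ordinary.
\item $z$ is \emph{pinned} if it is special, is a root of $M_1$, and either $t=0$ or $X(z)=0$.
\end{itemize}

\subsubsection{Definition}
The point of $\oY$ is \emph{good} if the following conditions hold.

a) If $t=1$, each $x_i$ is nonzero and has multiple part of degree $\le r$. If $t=0$, this holds for $x_1$, and $H_+H_-$ vanishes at no more than $r$ distinct roots of $\alpha$.

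b) Either (I) $X$ is free, or (II) $c=0$, $B$ is free, and at most $6m$ points are pinned.

\subsubsection{Lemma}
\label{count}
{\em In each closed fibre of $\oY\to Z$, the points of the closure of $Y$ which are not good lie in a subset of dimension at most $n+e+3-7m$.}

\subsubsection{Lemma}
\label{triv}
{\em For $6m\le h<h_0$, the complex $\Phi_f(\mathcal F|_{\oY_{h+1}})$ vanishes at every good point of $\oY_h$.}

We prove these in \ref{pfcount} and \ref{pftriv}, and deduce the Key Proposition in \ref{end}.

\subsection{The dimension count}
\label{pfcount}
Fix $M\in Z(k)$. By \ref{boundary}, a set of boundary points satisfies the bound of Lemma \ref{count} if the corresponding triples $(g,\alpha,\beta)$ have codimension at least $7m$.

\subsubsection{Condition a)}
\label{conda}
The elements of $V_n$ which are zero or have multiple part of degree $>r$ form a set of dimension $\le n+1-7m$.

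If $c\ne0$, the point is a solution of $\sum x_i^2=M$ in the normalization \eqref{x}. Given $x_1$, the equation $(x_2+\iota x_3)(x_2-\iota x_3)=M-x_1^2\ne0$ leaves one parameter, and similarly for $x_2,x_3$. In particular the fibres of $\pi$ have dimension at most $n+2$.

If $c=0$, each $x_i$ mentioned in a) is the product of $g$ and two independent linear combinations of $\alpha,\beta$, all nonzero. It determines $(g,\alpha,\beta)$ up to two parameters. In both cases we get the required bound.

Finally let $t=0$. The polynomial $H_+H_-$ depends only on $g$ and $\beta$. It is nonzero, because $w\neq0$ and $M$ is not a square. So it is a condition of codimension $>r$ on $\alpha$ to share more than $r$ roots with it.

From now on we assume a).

\subsubsection{Forms which are not free}
Fix $E$ and a nonzero symmetric form $W$ with values in $\CO(9r)$. We claim that the forms $B$ orthogonal to $W$ with $\disc B=M$ depend on at most one parameter.

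Consider the plane $W^\perp$ over $k(T)$. If $W$ is degenerate, the discriminant takes only square values on this plane, and there is no such $B$. Otherwise the plane is nondegenerate. Any solution is then obtained from a fixed one by multiplication by an element $\zeta$ of norm $1$ in a quadratic \'etale algebra over $k(T)$. The poles of $\zeta$ are bounded by a fixed divisor, since $B$ lies in a finite-dimensional space. So are its zeros, since $\zeta^{-1}$ is conjugate to $\zeta$. Thus $\zeta$ has finitely many possible divisors, and each determines it up to a constant element of norm $1$. This proves the claim.

If $c\ne0$, we may take $E=\CO^2$ and $B=X$. So the points where $X$ is not free depend on at most $27r+4$ parameters.

Let $c=0$, and let $d$ be the degree of the map $(\alpha:\beta):\PP^1\to\PP^1$. The orthogonal complement of $X$ in $\CO^3$ is $\CO(-d)^2$, as it is pulled back from the conic. If $X$ is not free, then $d\le9r$. The square of the common factor of $\alpha$ and $\beta$ divides $x_1$, so a) gives $\mu\le d+r/2\le10r$. If $B$ is not free either, there are at most $47r+3$ parameters for $W$, one for $B$, and $20r+2$ for $(\alpha,\beta)$.

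Both totals are less than $n-7m$.

\subsubsection{Pinned points}
It remains to treat the points with $c=0$ and more than $6m$ pinned points. There are finitely many choices for the set of pinned points, since they are roots of $M_1$.

Let $t=0$. Suppose that $z$ is a root of $M$ and of $\alpha$, and a simple root of $x_1$. Then $H_\pm(z)=\pm w(z)^2\ne0$, so $z$ is ordinary. Hence every pinned point is a multiple root of $x_1=g\alpha\beta$. This has codimension greater than $12m$.

Let $t=1$. Suppose that $\alpha=\beta=0$ at $l_1$ of the pinned points, and that there are $l_2$ others. At each of the others $g$ vanishes, and only simply by \ref{boundary}. As the point is special, one of the six polynomials $\alpha,\beta,\alpha\pm\beta,\alpha\pm\iota\beta$ vanishes there too. So $g$ vanishes at $l_2$ given points, one of the six at no fewer than $l_1+l_2/6$, and any other of the six at $l_1$. These three polynomials are nonzero and serve as coordinates, so the conditions are independent. The codimension is at least $2l_1+\frac76l_2>7m$.

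Lemma \ref{count} is proved. $\Box$

\subsection{A lifting lemma}
\label{lift}
Let $A$ be a noetherian henselian local $k$-algebra with residue field $k$, and let $I$ be a proper ideal. A bar denotes restriction to the closed fibre of $\PP^1_A$. For $z\in\PP^1(k)$ let $\CO_z$ be the henselization of $\PP^1_A$ at $z$. An element $u\in\CO_z$ with $\bar u\ne0$ is not a zero divisor, even modulo $I$. It defines a divisor in $\PP^1_A$ which is finite and flat over $A$.

{\bf Lemma.} {\em Let $B$ be a form on a bundle $E$ over $\PP^1_A$, with $\bar B$ free. Let $\Delta\in V_{2n}\otimes A$ be congruent to $\disc B$ modulo $I$. Let $D$ be a relative effective divisor of degree $\le9r+2$, and let $\Sigma\subset\PP^1(k)$ be a finite set containing the support of $\bar D$ and the zeros of $\bar B$. Suppose that for each $z\in\Sigma$ we are given a form $B_z$ over $\CO_z$ with $B_z\equiv B\bmod I$ and $\disc B_z=\Delta$.

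Then there is a form $B'\equiv B\bmod I$ on $E$ with $\disc B'=\Delta$, such that $B'=\gamma_z^*B_z$ for each $z\in\Sigma$, where $\gamma_z\in SL(E)(\CO_z)$ is trivial modulo $I$ and modulo $D$.}

\begin{proof}
Let $\mathcal V$ be the bundle of forms on $E$. It has rank $3$ and degree $3n$. Let $J$ be the divisor of zeros of $\bar B$. At $z\in\Sigma$ choose a basis $e_1,e_2$ of $E$ with $e_1\wedge e_2=1$, in which $B_z=(u,y,w)$ and $\bar u$ has the same order as $\bar B$.

Define a locally free subsheaf $\mathcal V'\subset\mathcal V$ by requiring, at each $z\in\Sigma$, that the first two entries lie in $u\,\CO_z(-D)$ and the third in $\CO_z(-D)$. Define $\mathcal L\subset\CO(2n)$ by the ideals $u\,\CO_z(-D)$. Both quotients are flat over $A$, and $\bar{\mathcal L}=\CO(2n)(-\bar D-J)$ has nonnegative degree. If $B'\equiv B_z\bmod\mathcal V'$ for all $z\in\Sigma$, then $\disc B'-\Delta$ is a section of $\mathcal L$.

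Pairing with $\bar B$ gives a surjection $\bar{\mathcal V}'\to\bar{\mathcal L}$; at $z\in\Sigma$ this is seen from the third entry. Its kernel contains $\mathcal N(-\bar D-J)$ with torsion quotient, where $\mathcal N=\bar B^\perp\subset\bar{\mathcal V}$ has rank $2$ and degree $n+\deg J$. By Serre duality
$$H^1(\mathcal N(-\bar D-J))^*\cong H^0(\mathcal N(\deg D-2-n)),$$
and this vanishes because $\bar B$ is free. Hence $H^1(\bar{\mathcal V}')=0$, and $H^0(\bar{\mathcal V}')\to H^0(\bar{\mathcal L})$ is onto.

So the global forms congruent to all the $B_z$ modulo $\mathcal V'$ make up an affine space over $A$. The map $B'\mapsto\disc B'-\Delta$ from this space to $H^0(\mathcal L)$ is smooth at $\bar B$. By Hensel's lemma its zero $B\bmod I$ lifts to a zero $B'$ over $A$.

At $z$ write $B'=(\lambda^2u,\,y+vu,\,w')$, where $\lambda\equiv1$ and $v\equiv0$ modulo $I$ and modulo $D$. Put $\gamma_ze_1=\lambda e_1$ and $\gamma_ze_2=\lambda^{-1}(e_2+ve_1)$. Then $\gamma_z^*B_z$ and $B'$ have the same first two entries and the same discriminant. They coincide because $u$ is not a zero divisor.
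\end{proof}

\subsection{Trivialization at a good point}
\label{pftriv}
Let $A_0$ be the henselian local ring of $\oY_h$ at a good point. Let $A$ be the henselization of $A_0[\varepsilon]$ at the closed point with $\varepsilon=0$, and let $I=(\varepsilon)$. Pull back the universal data $(M,E,B,\sigma,\tau,t)$ from $A_0$ to $A$. This is the \emph{constant} $A$-point of $\oY$.

We will construct an $A$-point of $\oY_{h+1}$ on which $f=\varepsilon$, which agrees with the constant one modulo $\varepsilon$, and which gives an isomorphic inverse image of $\mathcal F$.

This suffices. Indeed, let $A_1$ be the henselian local ring of $\oY_{h+1}$. The new point is a map $A_1\to A$ inducing the identity of $A_1/f=A_0=A/\varepsilon$. Since $\varepsilon$ is not a zero divisor, the maps $A_1/f^j\to A/\varepsilon^j$ are isomorphisms. So $A_1\to A$ is an isomorphism on completions, and hence an isomorphism. Thus $(\oY_{h+1},\mathcal F)$ is \'etale locally a constant family over the $f$-line, and $\Phi_f\mathcal F$ vanishes at our point by \ref{sheaves}.

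\subsubsection{}
Each root $z$ of $\bar M_1$ lifts to a root $\tilde z\in A$ of $M_1$. Let $S$ be empty in case (I), and the set of pinned points in case (II). Since $|S|\le6m\le h$, we may put
$$M'=sM_1',\qquad M_1'=M_1+\varepsilon\,T^{h-|S|}\prod_{z\in S}(T-\tilde z).$$
Then $M'\in Z_{h+1}(A)$ and $f(M')=\varepsilon$. Call the roots of $\bar M_1$ outside $S$ \emph{moving}.

If $z$ is not moving, then $M'/M$ is a unit of $\CO_z$. So $M'=\lambda_z^2M$ with $\lambda_z\equiv1\bmod\varepsilon$. Since $h<h_0$, the function $\lambda_\infty$ equals $1$ along the section $\infty$.

Let $\Sigma$ consist of $\infty$, the special points, and the zeros of $\bar X$ in case (I) or of $\bar B$ in case (II). For each $z\in\Sigma$ we define \emph{local data} $(E_z,B_z,\sigma_z,\tau_z)$ over $\CO_z$. They agree with the constant data modulo $\varepsilon$, and satisfy $\disc B_z=M'$ and $\sigma_z\wedge\tau_z=c$.

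(i) If $z$ is not moving, replace $B$ by $\lambda_zB$.

(ii) Let $z$ be moving, in case (I). Let $\theta$ be the translation of $\mathbb A^1_A$ which takes the root of $M_1'$ near $z$ to $\tilde z$. It is trivial modulo $\varepsilon$, and $M'=\lambda^2\theta^*M$ for a unit $\lambda\equiv1\bmod\varepsilon$. Take $(\theta^*E,\lambda\theta^*B,\theta^*\sigma,\theta^*\tau)$.

(iii) Let $z$ be moving, in case (II). The zeros of $\bar B$ are multiple roots of $\bar M$, so $z$ is special. It is not pinned, so $t=1$ and $\bar X(z)\ne0$. Thus $g(z)\ne0$, and exactly one of the sections \eqref{six} vanishes at $z$. So only one $x_i$ vanishes at $z$. By \eqref{x} it is a multiple of $B(\sigma',\sigma'')$, where $\sigma',\sigma''$ are among the sections \eqref{six} and $B(\sigma',\sigma')$ is a unit. Keep $E,\sigma,\tau$, and put
$$B_z(v,v')=B(v,v')+\frac{M-M'}{B(\sigma',\sigma')}\,(\sigma'\wedge v)(\sigma'\wedge v').$$
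This form has discriminant $M'$, and it gives the same $x_i$.

Let $X_z$ and $x_{i,z}$ be computed from the local data and the original $t$. In all three cases $\CO_z/x_{i,z}\cong\CO_z/x_i$ as $A$-algebras.

\subsubsection{}
Let $D$ be the sum of the section $\infty$ and of the divisors of $x_{i,z}$, over all pairs $(i,z)$ such that $z$ is special and a multiple root of $\bar x_i$. If $t=1$, condition a) gives $\deg D\le3r+1$. If $t=0$, then $x_1$ contributes at most $r$. Each of $\bar x_2=\bar x_3=g\alpha^2$ contributes at most $2r$ at the multiple roots of $\bar x_1$, and at most $2r$ elsewhere. So in both cases $\deg D\le9r+1$.

In case (II), apply Lemma \ref{lift} to $B$, the forms $B_z$, and $\Delta=M'$. The required $A$-point is $(E,B',\sigma,\tau,t)$.

In case (I), apply it to the form $X$ on $\CO^2$, the forms $X_z$, and $\Delta=c^2M'$. We obtain a form $X'$, and must realize $(X',c,M')$ by data $(E',B',\sigma',\tau')$.

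Over the open subset of $\PP^1_A$ where $X'\ne0$, such data exist and are unique up to a unique isomorphism. Indeed, after a constant change of basis we may assume locally that $X'=(u,y,w)$ with $u$ invertible. Then $\sigma',\varphi'\sigma'$ must be a basis of $E'$, with
$$\sigma'\wedge\varphi'\sigma'=u,\qquad \varphi'^2=M',\qquad \tau'=(y\sigma'+c\,\varphi'\sigma')/u.$$
Conversely, these formulas realize $(X',c,M')$, because $y^2-uw=c^2M'$.

At a zero $z$ of $\bar X$ we have $X'=\gamma_z^*X_z$. There we use the local data, with $(\sigma_z,\tau_z)$ transformed by $\gamma_z\in SL_2(\CO_z)$. By the uniqueness above and \'etale descent, the pieces glue over $\PP^1_A$. The result agrees with the constant data modulo $\varepsilon$. Together with $t$, it is the required $A$-point.

\subsubsection{}
In both cases let $X'$ and $x_i'$ belong to the new point. Then $X'\equiv X_z\bmod D$ for $z\in\Sigma$, so $X'(\infty)=X(\infty)$. The two points also have the same $t$ and $c$. By \ref{chart} they give the same preimage of $Y$, and it lies in the spectrum of $A^\flat=A/(c-\kappa t)$.

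The sheaf $\mathcal P_i$ depends only on the zero scheme of $x_i$ as a finite scheme over the base. So it remains to identify the zero schemes of $x_i$ and $x_i'$ over $A^\flat$. They have the same closed fibre, and we compare their components at each root $z$ of $\bar x_i$.

If $z$ is a simple root, both components are $\operatorname{Spec}A^\flat$.

If $z$ is a multiple root and special, then $x_{i,z}$ divides the equation of $D$, and hence divides $x_i'$. The quotient is $1$ modulo $\varepsilon$. Thus $\CO_z/x_i'=\CO_z/x_{i,z}\cong\CO_z/x_i$.

If $z$ is a multiple root and ordinary, then $i=2$ or $3$. At $z$ the functions $w$ and $H_\pm$ are units, and $\bar y$ has a simple zero. So $\eta=y/\sqrt{H_\pm}$ is an \'etale coordinate, and by \eqref{H} the component is $\operatorname{Spec}A^\flat[\eta]/(\eta^2-t^2)$. The same computation applies to $X'$ and $M'$, with the same $t$.

Lemma \ref{triv} is proved. $\Box$

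\subsection{}
\label{end}
Let $\mathcal G=\Phi_f(\mathcal F|_{\oY_{h+1}})$. By \ref{conda}, the sheaf $\mathcal F|_{\oY_{h+1}}$ is supported in dimension $\le h+n+3$. Hence $\mathcal G\in\pD^{\le h+n+2}$; that is, $\mathcal H^j\mathcal G$ is supported in dimension $\le h+n+2-j$. By Lemmas \ref{count} and \ref{triv}, the constructible set where $\mathcal G\ne0$ has fibres of dimension $\le n+e+3-7m$ over $Z_h$.

Consider the locus in $Z_h$ over which the set $\{\mathcal H^j\mathcal G\ne0\}$ has fibres of dimension $d$. It has dimension at most $h+n+2-j-d$. On it $\mathcal H^j\mathcal G$ contributes to the direct image only in degrees $\le j+2d$. The sum of these two bounds is
$$h+n+2+d\le h+2n+e+5-7m=h+\omega-1.$$
So the direct image of $\mathcal G$ lies in $\pD^{\le h+\omega-1}$. Since $\oY$ is proper over $Z$, this direct image is $\Phi_f(K|_{Z_{h+1}})$.

The Key Proposition \ref{key} is established, and Theorem \ref{main} follows. $\Box$

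\end{document}
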